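# The spectrum of the Green's function of the parabolic Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Green's function of the parabolic Anderson model (PAM) at a fixed time as a random operator on the line. We show that the integrated density of states of its eigenvalues, and that of its singular values, is an explicit transform of the law of a single diagonal entry. For the eigenvalues this gives a closed formula, at every time and every noise strength, in terms of the Fredholm determinant that solves the KPZ equation. Its large-time limit is the square of the Hastings–McLeod solution of Painlevé II. We also prove Anderson localization of the singular vectors and compute their mean localization length exactly. The proofs rest on an integration by parts formula that expresses the translation derivative of a correlation as a Poisson bracket.

## 1. Introduction

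The parabolic Anderson model (PAM) linearizes the Kardar–Parisi–Zhang (KPZ) equation and gives the partition function of the continuum directed polymer [2]. Its Green's function solves
$$
\partial_t Z_\beta(t,x\,|\,s,y)=\tfrac12\partial_{xx}Z_\beta(t,x\,|\,s,y)+\beta Z_\beta(t,x\,|\,s,y)W(t,x),\qquad Z_\beta(s,x\,|\,s,y)=\delta(x-y),
$$
where $W$ is space-time white noise. Alberts, Janjigian, Rassoul-Agha and Seppäläinen [1] constructed this field for all arguments at once. They proved that the kernel
$$
Z(x,y)=Z_\beta(t,x\,|\,0,y)
$$
is strictly totally positive; see also [24]. By the classical theory of such kernels, the restriction $Z_I$ of $Z$ to a compact interval $I$ has positive simple eigenvalues $\lambda_1>\lambda_2>\cdots$. This paper determines how they are distributed when $I$ is long.

These eigenvalues control the free energy of many polymers. By the Karlin–McGregor formula,
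$$
\prod_i(1+u\lambda_i)=\sum_{k\ge0}u^k\int_{x_1<\dots<x_k,\ x_i\in I}\det\big[Z(x_i,x_j)\big]_{i,j=1}^k\,dx \tag{1.1}
$$
is the partition function of a gas of non-crossing polymers with fugacity $u$, each ending where it started. This gas is a basic model of a vortex glass [21, 11].

If the noise did not depend on time, $Z$ would be the semigroup of the white noise Schrödinger operator. The density of states of that operator was found from a scalar Riccati equation [12, 19]. In our problem the disorder is two-dimensional, and the corresponding Riccati equation is operator-valued.

### 1.1. Summary of main results

Let $N(\lambda)$ be the number of eigenvalues above $\lambda$ per unit length.

(i) For all $t>0$ and $\beta\ne0$,
$$
\int_0^\infty\frac{N(\lambda)\,d\lambda}{1+u\lambda}=\frac{\mathbb E\big[Z(0,0)\,e^{-uZ(0,0)/\beta^2}\big]}{\mathbb E\big[e^{-uZ(0,0)/\beta^2}\big]}.
$$
Thus the quenched free energy of infinitely many non-crossing polymers is determined by the law of one polymer. The same identity holds for $Z^*Z$, with $2\beta^2$ in place of $\beta^2$. See Theorem 2.1.

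(ii) The function $N$ has a closed form in terms of the Fredholm determinant of the KPZ equation. It is real analytic and strictly decreasing on $(0,\infty)$. See Theorem 2.2.

(iii) As $t\to\infty$, the rescaled function $N$ converges to $q^2$, where $q$ is the Hastings–McLeod solution of Painlevé II. For singular values the limit is given by the GOE Tracy–Widom law. See Corollary 2.3.

(iv) The operator $Z^*Z$ on $L^2(\mathbb R)$ has pure point spectrum. Its eigenfunctions with positive eigenvalue decay exponentially, and their mean localization length is an explicit function of the density of states. See Theorems 2.5 and 2.6.

We do not prove localization for the non-self-adjoint operator $Z$ itself.

### 1.2. Methods

Formally, white noise is the Gibbs measure of the Hamiltonian $\frac12\int W^2$. This Hamiltonian generates spatial translations for the Poisson bracket $\{F,G\}=\iint DF\,\partial_z DG\,ds\,dz$, where $D$ is the Malliavin derivative. Hence the derivative of a correlation under translation is an expected bracket.

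For two entries of the Green's function the bracket can be computed: it swaps the endpoints of the two polymers. We prove this for the O'Connell–Yor polymer, where it is a telescoping sum, and pass to the limit.

We then make two choices of observables. Pairing $e^{-uZ(0,0)/\beta^2}$ with the logarithm of (1.1) gives the density of states. Pairing an eigenvalue of $Z^*Z$ with its own eigenfunction gives a flow that slides the eigenfunction along the interval. The law of the eigenfunction is invariant under this flow up to boundary terms, and this forces localization.

Known exact formulas for the KPZ equation enter only in (ii) and (iii).

### 1.3. Related work

The closest work on this spectrum is numerical. Mu, Saberi and Kardar [26] computed eigenvalues of products of polymer transfer matrices. They found the linear spectral edge predicted by the replica calculations of Kardar [21] and Emig and Kardar [11]. For a fixed number of non-crossing polymers, see [4, 8]. We know of no earlier formula for the density of states of $Z$, and of no earlier localization result for $Z^*Z$.

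Exact densities of states go back to Dyson's chain [10], Frisch and Lloyd [12] and Halperin [19]. Fyodorov and Le Doussal [13] recently solved a model with finitely many channels. Localization with one or finitely many channels is classical [16, 22].

The law of $Z(0,0)$ was found in [3, 6, 9, 33]. The appearance of free-fermion thermodynamic functions in its short-time large deviations was observed in [23].

Several ideas that we use come from elsewhere.

- The general integration by parts identity is the classical KMS condition [14].
- The swapping bracket is a continuum form of the standard Poisson bracket on planar networks [15]. The flows generated by eigenvalues are Toda flows [25].
- Gu and Quastel [17] introduced an integration by parts formula for the KPZ height function. Its developments in [18, 32] express covariances through coalescence of polymers. Proposition 3.2 is a counterpart for the full two-parameter kernel.
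- Proposition 5.4 is analogous to the Dirichlet spectral measures of certain random Jacobi matrices [27].

### 1.4. Organization of the paper

Section 2 fixes the setting and states the results. Section 3 proves the integration by parts formula. Section 4 treats the density of states, and Section 5 treats localization. Appendix A contains the convergence of the semi-discrete model.

## 2. Setting and results

### 2.1. Setting

Fix $t>0$ and $\beta\neq0$, and let $\rho_t$ be the heat kernel. We use the following facts from [1, Sections 2 and 3].

- Almost surely, the Green's function is continuous and satisfies the Chapman–Kolmogorov identity. Moreover, $\det[Z(x_i,y_j)]>0$ whenever $x_1<\dots<x_k$ and $y_1<\dots<y_k$.
- The kernel $Z(\cdot+a,\cdot+a)$ is $Z$ evaluated in the spatially shifted noise. The law of $Z$ is invariant under $(x,y)\mapsto(-x,-y)$.
- The field $Z(x,y)/\rho_t(x-y)$ is stationary in $x$ and in $y$ separately. Its supremum over a unit square has finite moments of all orders.
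- With $T=\beta^4t$, the field $Z(x,y)$ has the law of $\beta^2Z_1(T,\beta^2x\,|\,0,\beta^2y)$.

Throughout, $K$ denotes one of two kernels, indexed by $\alpha\in\{1,2\}$:
$$
K=Z\quad(\alpha=1),\qquad\quad K(x,y)=(Z^*Z)(x,y)=\int_{\mathbb R} Z(z,x)Z(z,y)\,dz\quad(\alpha=2).
$$
We put $\kappa=\alpha\beta^2$. For a compact interval $I$, let $K_I$ be the operator on $L^2(I)$ with kernel $K$. Its nonzero eigenvalues $\lambda_i$ are positive and simple (Lemma 3.1). For $I=[0,L]$ set
$$
N_L(\lambda)=L^{-1}\#\{i:\lambda_i>\lambda\}.
$$

### 2.2. The density of states

**Theorem 2.1.** *There is a deterministic, nonincreasing, right-continuous function $N:(0,\infty)\to[0,\infty)$ such that, almost surely, $N_L\to N$ at every continuity point of $N$. It is determined by*
$$
\int_0^\infty\frac{N(\lambda)\,d\lambda}{1+u\lambda}=\frac{\mathbb E\big[K(0,0)\,e^{-uK(0,0)/\kappa}\big]}{\mathbb E\big[e^{-uK(0,0)/\kappa}\big]},\qquad u\ge0. \tag{2.1}
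$$
*Moreover, $L^{-1}\log\det(1+uK_{[0,L]})$ converges almost surely and in $L^1$ to $u$ times this quantity.*

Put $\zeta=(T/2)^{1/3}$ and define
$$
Q(s)=\det(1-\mathcal K_s)_{L^2(0,\infty)},\qquad \mathcal K_s(x,y)=\int_{\mathbb R}\frac{\operatorname{Ai}(x+s+r)\operatorname{Ai}(y+s+r)}{1+e^{-\zeta r}}\,dr .
$$
The exact solution of the KPZ equation [3], in the form given in [5, Section 3], states that
$$
\mathbb E\exp\big(-e^{T/24-\zeta s}Z_1(T,0\,|\,0,0)\big)=Q(s),\qquad s\in\mathbb R. \tag{2.2}
$$

**Theorem 2.2.** *Let $K=Z$. The function $Q$ is entire and has no zeros in the strip $|\operatorname{Im}s|\le\pi/\zeta$. For all $s\in\mathbb R$,*
$$
N\big(e^{\zeta s-T/24}\big)=\frac{\beta^2}{\pi\zeta}\,\operatorname{Im}\frac{Q'(s-i\pi/\zeta)}{Q(s-i\pi/\zeta)}. \tag{2.3}
$$
*In particular, $N$ is real analytic and strictly decreasing on $(0,\infty)$.*

Let $F_1$ and $F_2$ be the GOE and GUE Tracy–Widom distribution functions [35]. Recall that $(\log F_2)''=-q^2$, where $q''=sq+2q^3$ and $q\sim\operatorname{Ai}$ at $+\infty$.

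**Corollary 2.3.** *For every $s\in\mathbb R$,*
$$
\lim_{t\to\infty}\frac{\zeta^2}{\beta^2}\,N\big(e^{\alpha(\zeta s-T/24)}\big)=
\begin{cases}
q(s)^2, & K=Z,\\[2pt]
-\dfrac12\dfrac{d^2}{ds^2}\log F_1(2^{2/3}s), & K=Z^*Z.
\end{cases}
$$

**Remark 2.4.** As $s\to-\infty$ we have $q(s)^2\sim|s|/2$. In the variable $\epsilon=t^{-1}\log\lambda$, this regime reads $N\approx\beta^{-2}(-\beta^4/24-\epsilon)$. This is the linear edge seen in [26].

### 2.3. Localization

**Theorem 2.5.** *Let $K=Z^*Z$. Almost surely, the integral operator $K$, defined on the compactly supported functions in $L^2(\mathbb R)$, is essentially self-adjoint. Its closure has pure point spectrum. The orthogonal complement of its null space has an orthonormal basis of eigenfunctions, each of which decays exponentially.*

The size of the eigenfunctions can be computed exactly. For $\varphi\in L^2[0,L]$ of norm one, define the quantiles
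$$
y_\varphi(\tau)=\inf\Big\{y:\int_0^y\varphi^2\ge\frac1{1+e^{-\tau}}\Big\},\qquad \Delta_r(\varphi)=y_\varphi(r)-y_\varphi(-r).
$$
Thus $\Delta_r(\varphi)$ is the length of the interval that remains after mass $1/(1+e^r)$ is discarded at each end.

**Theorem 2.6.** *Let $K=Z^*Z$, and let $\varphi_i$ be the normalized eigenfunctions of $K_{[0,L]}$. For every $r>0$ and $h\in C_c^\infty(0,\infty)$,*
$$
\lim_{L\to\infty}\frac1L\,\mathbb E\sum_ih(\lambda_i)\,\Delta_r(\varphi_i)=\frac{r}{\beta^2}\int_0^\infty h(\lambda)N(\lambda)\frac{d\lambda}{\lambda}.
$$

The eigenvalues have density $-dN$. Where $N'$ exists and is nonzero, the theorem therefore says that the mean of $\Delta_r$ over eigenfunctions at $\lambda$ equals $2r\,\xi(\lambda)$ for every $r$, where
$$
\xi(\lambda)=\frac{N(\lambda)}{2\beta^2\lambda\,|N'(\lambda)|}.
$$
For comparison, a profile $\varphi^2\propto e^{-|x|/\xi}$ has $\Delta_r\sim2r\xi$ as $r\to\infty$. The theorem concerns means. It does not identify the decay rate of each individual eigenfunction.

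## 3. Integration by parts

### 3.1. Preliminaries

**Lemma 3.1.** *The supremum of $K$ over a compact set has finite moments of all orders. Almost surely, $K$ is continuous and strictly totally positive, and*
$$
K(x,y)\le C(\omega)(1+|x|+|y|)\,e^{-(x-y)^2/4t}. \tag{3.1}
$$
*Each $K_I$ is trace class, with trace $\int_IK(x,x)\,dx$. Its nonzero eigenvalues are positive and simple.*

*Proof.* The suprema of $Z(x,y)/\rho_t(x-y)$ over unit squares are identically distributed and have all moments. By the Borel–Cantelli lemma,
$$
Z(x,y)\le C(\omega)(1+|x|+|y|)^{1/2}\rho_t(x-y).
$$
These two facts give the moment bound, continuity and (3.1) for both kernels. They also show that $y\mapsto Z(\cdot,y)$ is continuous into $L^2(\mathbb R)$.

Strict total positivity passes to $Z^*Z$ by Andréief's identity. The operator $K_I$ is a product of two Hilbert–Schmidt operators; for $K=Z$ this follows from Chapman–Kolmogorov at time $t/2$. The last assertion is the Kellogg–Gantmacher theorem for continuous strictly totally positive kernels [30]. ∎

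### 3.2. The bracket

An *observable* is a random variable $F=\Phi(K|_{J\times J})$. Here $J$ is a compact interval, and $\Phi$ is a $C^1$ function on $L^2(J\times J)$ whose gradient has at most polynomial growth. When $\alpha=2$, we take $\Phi$ on the subspace of symmetric kernels, so that its gradient is symmetric.

We write $\nabla F\in L^2(\mathbb R^2)$ for the gradient at $K$, extended by zero. We write $F_a$ for $\Phi$ evaluated at $K(\cdot+a,\cdot+a)$; this is an observable on $J+a$. Define
$$
\{F,G\}=\kappa\int_{\mathbb R^4}\nabla F(x,y)\,\nabla G(x',y')\,\frac{\operatorname{sgn}(x'-x)+\operatorname{sgn}(y'-y)}{2}\,K(x,y')K(x',y). \tag{3.2}
$$
By Cauchy–Schwarz,
$$
|\{F,G\}|\le\kappa\,\|\nabla F\|\,\|\nabla G\|\,\|K\|^2_{L^2(J'\times J')} \tag{3.3}
$$
for any $J'$ containing both intervals. In particular, $a\mapsto\mathbb E\{F,G_a\}$ is continuous.

**Proposition 3.2.** *For all observables $F,G$ and all $a\in\mathbb R$,*
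$$
\mathbb E[FG_a]-\mathbb E[FG]=-\int_0^a\mathbb E\{F,G_c\}\,dc. \tag{3.4}
$$

We prove this first for the O'Connell–Yor polymer [29]. Let $\delta=t/n$ and $\eta=\sqrt\delta$. Define independent two-sided standard Brownian motions $b_1,\dots,b_n$ by
$$
\int\phi\,db_j=\eta^{-1}\iint\mathbf 1_{((j-1)\delta,j\delta]}(s)\,\phi(v+j\eta)\,W(ds\,dv).
$$
Put $B_j(z)=\beta b_j(z)-(\eta^{-1}+\beta^2/2)z$ and
$$
(U_j\psi)(z)=\int_{-\infty}^ze^{B_j(z)-B_j(y)}\psi(y)\,dy .
$$
Let $U(x,y)$ be the kernel of $U_n\cdots U_1$, and set $Z^{(n)}(x,y)=\eta^{-n}U(x+n\eta,y)$.

**Lemma 3.3.** *For every $(x,y)$, we have $Z^{(n)}(x,y)\to Z(x,y)$ in $L^2(\mathbb P)$. For $n$ large, the second moments of $Z^{(n)}(x,y)$ are bounded uniformly in $n,x,y$.*

Convergence of this kind is known [28]. We prove this version in Appendix A.

*Proof of Proposition 3.2.*

**Step 1: the Gaussian identity.** Let $D_{j,z}$ be the Malliavin derivative with respect to $db_j(z)$. Suppose that $F,G$ are functionals of $b_1,\dots,b_n$ such that $F$, $G$, $DF$, $DG$ and $\partial_zDG$ are square integrable. Then
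$$
\frac d{da}\mathbb E[FG_a]=-\mathbb E\sum_{j=1}^n\int D_{j,z}F\;\partial_zD_{j,z}G_a\,dz. \tag{3.5}
$$
Indeed, let $F^{k},G^{k}$ be the symmetric chaos kernels. The kernels of $G_a$ are those of $G$ translated by $a$ in every variable. So both sides equal
$$
-\sum_kk\cdot k!\,\langle F^k,\partial_1G^k(\cdot-a)\rangle,
$$
and this series converges uniformly in $a$ by Cauchy–Schwarz.

**Step 2: the bracket of two matrix elements.** For $f,g\in C_c^\infty(\mathbb R)$, set
$$
\psi_0=g,\qquad\psi_j=U_j\psi_{j-1},\qquad\psi^*_{n+1}=f,\qquad\psi_j^*=U_j^{\mathsf T}\psi^*_{j+1}.
$$
Then $D_{j,z}\langle f,Ug\rangle=\beta\psi_j(z)\psi_j^*(z)$. Define $\tilde\psi_j,\tilde\psi_j^*$ in the same way from a second pair $\tilde f,\tilde g$.

The factors $e^{\pm B_j(z)}$ cancel in the product $\psi_j\tilde\psi_j^*$. This product is therefore $C^1$ and compactly supported, and
$$
(\psi_j\tilde\psi^*_j)'=\psi_{j-1}\tilde\psi_j^*-\psi_j\tilde\psi^*_{j+1}.
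$$
The same holds for every other placement of the tildes. For $0\le j\le n$, put
$$
H_j(z)=\int_{-\infty}^z\psi_j\tilde\psi^*_{j+1},\qquad \tilde H_j(z)=\int_{-\infty}^z\tilde\psi_j\psi^*_{j+1},\qquad c_j=\int H_j\,d\tilde H_j .
$$
Then $\psi_j\tilde\psi_j^*=H_{j-1}-H_j$ and $\tilde\psi_j\psi_j^*=\tilde H_{j-1}-\tilde H_j$. Also, $H_j(\infty)$ and $\tilde H_j(\infty)$ do not depend on $j$. Regrouping the four factors and integrating by parts gives
$$
\int\psi_j\psi_j^*\,(\tilde\psi_j\tilde\psi_j^*)'\,dz=\int(H_{j-1}-H_j)\,d\tilde H_{j-1}-\int(\tilde H_{j-1}-\tilde H_j)\,dH_j=c_{j-1}-c_j .
$$
The sum over $j$ telescopes to
$$
c_0-c_n=\int_{\mathbb R^4} f(x)g(y)\tilde f(x')\tilde g(y')\,\big(\mathbf 1_{y<y'}-\mathbf 1_{x'<x}\big)\,U(x,y')U(x',y).
$$
The difference of indicators equals the sign factor in (3.2) almost everywhere.

Now let $F,G$ be bounded $C^1$ functions, with bounded gradients, of finitely many variables $\langle f,Z^{(n)}g\rangle$. The integrability needed in Step 1 holds because only the Brownian motions on a compact interval are involved. By (3.5) and the chain rule, (3.4) holds with $Z^{(n)}$ in place of $K$ and with $\kappa=\beta^2$.

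**Step 3: the case $K=Z$.** The bracket is a quadratic expression in $Z^{(n)}$ with bounded coefficients. Lemma 3.3 therefore lets us send $n\to\infty$, which gives (3.4) for the corresponding functions of $Z$. Truncation extends it to gradients of polynomial growth.

For a general observable, take an orthonormal basis of $L^2(J)$ consisting of smooth functions supported in the interior of $J$. Let $P_m$ project onto its first $m$ elements. The observables $\Phi(P_mZP_m)$ are of the type already treated. They and their gradients converge almost surely to $F$ and $\nabla F$, with bounds polynomial in $\|Z\|_{L^2(J\times J)}$. Approximate $G$ in the same way, and use (3.3) and dominated convergence.

**Step 4: the case $K=Z^*Z$.** Replace $K(x,y)$ by $\int_{-R}^RZ(z,x)Z(z,y)\,dz$. This turns $F$ and $G$ into observables of $Z$, to which Step 3 applies. As $R\to\infty$, the gradient of $F$ with respect to $Z(z,y)$ converges in $L^2(\mathbb R^2)$ to $2\int\nabla F(x,y)Z(z,x)\,dx$, and similarly for $G_c$.

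All terms are dominated by a polynomial in $\|Z\|_{L^2(\mathbb R\times J')}$. So (3.4) holds, with the bracket of $F$ and $G$ given by
$$
2\beta^2\int\nabla F(x,y)\nabla G(x',y')\big(\operatorname{sgn}(z'-z)+\operatorname{sgn}(y'-y)\big)Z(z,x)Z(z,y')Z(z',x')Z(z',y).
$$
The term with $\operatorname{sgn}(z'-z)$ changes sign under the simultaneous exchange $z\leftrightarrow z'$, $x\leftrightarrow y$, $x'\leftrightarrow y'$, so it vanishes. In the other term, integration over $z,z'$ gives $K(x,y')K(x',y)$. Symmetrizing under $x\leftrightarrow y$, $x'\leftrightarrow y'$ yields (3.2) with $\kappa=2\beta^2$. ∎

## 4. The density of states

Fix $u>0$. Write $K[x_1,\dots,x_k]=\det[K(x_i,x_j)]$ and define
$$
\mathcal D_I=\sum_{k\ge0}\frac{u^k}{k!}\int_{I^k}K[x_1,\dots,x_k]\,dx=\prod_i(1+u\lambda_i),
$$
$$
R_I(x)=\frac1{\mathcal D_I}\sum_{k\ge0}\frac{u^k}{k!}\int_{I^k}K[x,x_1,\dots,x_k]\,dx_1\cdots dx_k .
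$$
Differentiating the series gives
$$
\partial_b\log\mathcal D_{[a,b]}=uR_{[a,b]}(b),\qquad \partial_a\log\mathcal D_{[a,b]}=-uR_{[a,b]}(a). \tag{4.1}
$$

We use the Hadamard–Fischer inequality: the determinant of a totally nonnegative matrix is at most the product of the determinants of its leading block and the complementary trailing block [31, Chapter 1]. It implies that
$$
0\le\log\mathcal D_I\le u\int_IK(x,x)\,dx,\qquad \mathcal D_{[a,c]}\le\mathcal D_{[a,b]}\mathcal D_{[b,c]}\quad(a<b<c). \tag{4.2}
$$
It also gives $0\le R_I(x)\le K(x,x)$ whenever $x$ is not interior to $I$.

The next identity is exact in every finite volume.

**Lemma 4.1.** *Let $X=e^{-uK(0,0)/\kappa}$. For every $L>0$,*
$$
\mathbb E\big[X\log\mathcal D_{[0,L]}\big]=uL\,\mathbb E\big[XK(0,0)\big].
$$

*Proof.* Fix $b>0$ and let $\varepsilon=b/m$. For $0\le i\le m$, choose a smooth probability density $f_i$ supported in $((i-1)\varepsilon,i\varepsilon)$. For $c\ge0$, put $f_0^c=f_0$ and $f_i^c=f_i(\cdot-c)$ for $i\ge1$. The supports are ordered, so the matrix
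$$
A^c_{ij}=\langle f_i^c,Kf_j^c\rangle,\qquad 0\le i,j\le m,
$$
is totally nonnegative. Let $\hat A^c$ be its block with $i,j\ge1$, and take
$$
F=e^{-uA_{00}/\kappa},\qquad G_c=\log\det(1+u\varepsilon\hat A^c).
$$
These are observables. Indeed $A_{00}\ge0$ and the determinant is at least $1$, so the exponential and the logarithm may be modified outside these ranges.

The sign factor in (3.2) equals $1$ on the supports of $\nabla F$ and $\nabla G_c$. Hence
$$
\{F,G_c\}=-uF\sum_{i,j\ge1}A^c_{0j}\big[u\varepsilon(1+u\varepsilon\hat A^c)^{-1}\big]_{ji}A^c_{i0}=-uF\,(A_{00}-R^\varepsilon_c).
$$
Here $R_c^\varepsilon$ is a Schur complement. Expanding in principal minors, with $S$ ranging over subsets of $\{1,\dots,m\}$, gives
$$
R_c^\varepsilon=\frac{\sum_S(u\varepsilon)^{|S|}\det A^c_{\{0\}\cup S}}{\sum_S(u\varepsilon)^{|S|}\det A^c_S}\in[0,A_{00}].
$$

As $\varepsilon\to0$, these sums converge to the Fredholm series above. Thus $F\to X$, $G_c\to\log\mathcal D_{[c,b+c]}$ and $R_c^\varepsilon\to R_{[c,b+c]}(0)$. All of them are bounded by a constant times $1+\sup K$, with the supremum taken over a compact set. Proposition 3.2 therefore gives, for $a>0$,
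$$
\mathbb E\big[X(\log\mathcal D_{[a,b+a]}-\log\mathcal D_{[0,b]})\big]=u\int_0^a\mathbb E\big[X\big(K(0,0)-R_{[c,b+c]}(0)\big)\big]dc .
$$
Divide by $ua$, let $a\downarrow0$, and use (4.1):
$$
\mathbb E\big[X\big(R_{[0,b]}(b)-R_{[0,b]}(0)\big)\big]=\mathbb E\big[X\big(K(0,0)-R_{[0,b]}(0)\big)\big].
$$
The terms with $R_{[0,b]}(0)$ cancel. Integrating over $b\in(0,L)$ and using (4.1) again proves the lemma. ∎

*Proof of Theorem 2.1.* Spatial shifts of white noise are mixing, and $\mathcal D_I$ is increasing in $I$. By (4.2) and Kingman's subadditive ergodic theorem, $L^{-1}\log\mathcal D_{[0,L]}$ converges almost surely and in $L^1$ to a constant $p(u)$, and $p(u)\le\mathbb E\log\mathcal D_{[0,1]}$. Since $X$ is bounded, Lemma 4.1 gives
$$
p(u)\,\mathbb E X=u\,\mathbb E[XK(0,0)].
$$
By monotonicity in $u$, the almost sure convergence holds for all $u>0$ simultaneously.

Next,
$$
\frac1L\log\mathcal D_{[0,L]}=u\int_0^\infty\frac{N_L(\lambda)\,d\lambda}{1+u\lambda},\qquad\int_0^\infty N_L(\lambda)\,d\lambda=\frac1L\int_0^LK(x,x)\,dx .
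$$
The last quantity converges almost surely. By Helly's theorem, every sequence $L\to\infty$ has a subsequence along which $N_L$ converges to some $N$ at its continuity points. Along a further subsequence, $N_L\,d\lambda$ converges vaguely on $[0,\infty)$ to $N\,d\lambda+m_0\delta_0$ for some $m_0\ge0$. Then
$$
\frac{p(u)}{u}=m_0+\int_0^\infty\frac{N(\lambda)\,d\lambda}{1+u\lambda}.
$$
By dominated convergence, $u^{-1}\mathbb E\log\mathcal D_{[0,1]}\to0$ as $u\to\infty$. Hence $m_0=0$.

So every limit point satisfies (2.1) for $u>0$, and also for $u=0$ by monotone convergence. The Stieltjes transform determines $N$. ∎

*Proof of Theorem 2.2.* We have $\mathcal K_s=\mathcal A_s\mathcal A_s^{\mathsf T}$, where $\mathcal A_s$ has kernel $\operatorname{Ai}(x+s+r)(1+e^{-\zeta r})^{-1/2}$. On horizontal strips, $\operatorname{Ai}(z)$ decays superexponentially as $\operatorname{Re}z\to+\infty$ and is $O(e^{C\sqrt{|z|}})$ as $\operatorname{Re}z\to-\infty$. So $s\mapsto\mathcal A_s$ is entire with values in the Hilbert–Schmidt operators, and $Q$ is entire.

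Put $\lambda(s)=e^{\zeta s-T/24}$. By scaling and (2.2), $Q(s)=\mathbb E\exp(-Z(0,0)/(\beta^2\lambda(s)))$. Then (2.1) with $u=1/\lambda(s)$ gives
$$
\frac{Q'(s)}{Q(s)}=\frac\zeta{\beta^2}\int_0^\infty\frac{N(\lambda)\,d\lambda}{\lambda+\lambda(s)} .
$$
The right side is analytic for $|\operatorname{Im}s|<\pi/\zeta$. So the identity extends to that strip, and $Q$ has no zeros there.

For real $s$ and $\theta\uparrow\pi$, the point $-\lambda(s-i\theta/\zeta)$ approaches $\lambda(s)$ from the upper half-plane. The imaginary part of the integral is $\pi$ times a Poisson integral of $N$. It is therefore bounded near each point of $(0,\infty)$, and it converges to $\pi N(\lambda(s))$ at continuity points.

A zero of $Q$ on the line $\operatorname{Im}s=-\pi/\zeta$ would make $\operatorname{Im}(Q'/Q)$ unbounded on the adjacent half-disc. So there is no such zero, and by conjugation there is none on $\operatorname{Im}s=\pi/\zeta$. This proves (2.3) at continuity points of $N$.

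The right side of (2.3) is continuous and $N$ is monotone, so (2.3) holds everywhere. Finally, $N$ is analytic, monotone and integrable with positive integral, so it is strictly decreasing. ∎

*Proof of Corollary 2.3.* Write $K(0,0)/\kappa=e^{\alpha(\zeta Y_T-T/24)}$. If $\alpha=1$, then $Y_T$ converges in law to $F(s)=F_2(s)$ [3].

If $\alpha=2$, put $\mathfrak h_T(x)=\zeta^{-1}\big(\log Z_1(T,2\zeta^2x\,|\,0,0)+T/24\big)$. By scaling, $Y_T$ has the law of
$$
\frac1{2\zeta}\log\Big(\zeta^2\int e^{2\zeta\mathfrak h_T(x)}dx\Big).
$$
We use three known results.

- The process $\mathfrak h_T$ converges in law, uniformly on compact sets, to $\mathcal A(x)-x^2$, where $\mathcal A$ is the Airy$_2$ process [36, 37].
- The variables $\sup_x(\mathfrak h_T(x)+x^2/2)$, $T\ge1$, are bounded above in probability [7, Proposition 4.2].
- The maximum of $\mathcal A(x)-x^2$ has distribution function $F(s)=F_1(2^{2/3}s)$ [20].

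By Laplace's method, $Y_T$ converges in law to this $F$.

In both cases, put $b=\alpha\zeta$. Then
$$
f_T(s):=-\log\mathbb E\exp(-e^{b(Y_T-s)})\longrightarrow-\log F(s).
$$
Let $n_T(s)=\zeta^2\beta^{-2}N(e^{\alpha(\zeta s-T/24)})$. Integrating (2.1) in $u$ gives
$$
f_T(s)=\frac1\zeta\int n_T(r)\log(1+e^{b(r-s)})\,dr,\qquad \frac{f_T''(s)}{\alpha}=\tilde n_T(s):=\int n_T(r)\,\pi_b(r-s)\,dr,
$$
where $\pi_b(x)=be^{bx}/(1+e^{bx})^2$ is a probability density.

Since $n_T$ is nonnegative and nonincreasing, $f_T$ is convex and $f_T'$ is concave. Hence $f_T'$, and then $f_T''$, converge to the corresponding derivatives of the smooth limit. Thus $\tilde n_T\to-\alpha^{-1}(\log F)''$ pointwise.

It remains to remove the smoothing. For $\varepsilon>0$ and $x\le0$ we have $\pi_b(x-\varepsilon)\le4e^{-b\varepsilon}\pi_b(x)$. Together with the monotonicity of $n_T$, this gives
$$
\tilde n_T(s+\varepsilon)-4e^{-b\varepsilon}\tilde n_T(s)\le n_T(s)\le(1+e^{-b\varepsilon})\,\tilde n_T(s-\varepsilon).
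$$
Let $T\to\infty$ and then $\varepsilon\to0$. ∎

## 5. Localization

In this section $K=Z^*Z$. Put $\psi_y=Z(\cdot,y)\in L^2(\mathbb R)$ and
$$
A_I=\int_I\psi_y\otimes\psi_y\,dy.
$$
The operators $A_I$ and $K_I$ have the same nonzero eigenvalues. If $e_i$ are the normalized eigenvectors of $A_I$, then
$$
\varphi_i(y)=\lambda_i^{-1/2}\langle e_i,\psi_y\rangle,\qquad \sum_i\lambda_i\varphi_i(y)^2\le K(y,y), \tag{5.1}
$$
where the inequality is Bessel's.

For $f\in C_c^\infty(0,\infty)$, write $f_I(x,y)=\sum_if(\lambda_i)\varphi_i(x)\varphi_i(y)$ for the kernel of $f(K_I)$. Unless stated otherwise, $I=[0,L]$.

### 5.1. Moving one eigenfunction

**Lemma 5.1.** *Let $f,h\in C_c^\infty(0,\infty)$ and $y_1,\dots,y_k\in I$. Put $\tau_l=\int_0^{y_l}f_I(x,x)\,dx$. If $\Phi\in C^1(\mathbb R^k)$ is bounded and has bounded gradient, then*
$$
\mathbb E\big[\Phi(\tau)\big(h_I(0,0)-h_I(L,L)\big)\big]=\kappa\,\mathbb E\sum_l\partial_l\Phi(\tau)\int_0^{y_l}\!\!\int_{y_l}^Lh_I(x,x')f_I(x,x')\,dx'\,dx. \tag{5.2}
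$$

*Proof.* Let $g(\lambda)=\int_0^\lambda h(r)\,dr/r$, and extend $f,g$ by zero to $\lambda\le0$. Take $F=\Phi(\tau)$ and $G=\operatorname{tr}g(K_I)$.

Both are observables. To see this, write $f(K_I)=K_I\tilde f(K_I)K_I$ with $\tilde f(\lambda)=f(\lambda)/\lambda^2$. Represent $\tilde f(K_I)$ by Fourier inversion and differentiate by Duhamel's formula. The same argument applies to $g$.

We have $G_a=\operatorname{tr}g(A_{I+a})$, so by (5.1)
$$
\partial_aG_a|_{a=0}=\langle\psi_L,g'(A_I)\psi_L\rangle-\langle\psi_0,g'(A_I)\psi_0\rangle=h_I(L,L)-h_I(0,0). \tag{5.3}
$$
Also, $\nabla G=g'(K_I)$ and $K_Ig'(K_I)=h(K_I)$. Substituting in (3.2) gives
$$
\{F,G\}=\kappa\langle\nabla F,\Pi K_I-K_I\Pi\rangle,\qquad\Pi(x,x')=\tfrac12\operatorname{sgn}(x'-x)\,h_I(x,x').
$$
The operator $\Pi$ is antisymmetric. Differentiating $e^{\varepsilon\Pi}K_Ie^{-\varepsilon\Pi}$ shows that the derivative of $f(K_I)$ in the direction $\Pi K_I-K_I\Pi$ is $\Pi f(K_I)-f(K_I)\Pi$. So the derivative of $\tau_l$ in this direction is
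$$
\int_0^{y_l}\!\!\int_0^L\operatorname{sgn}(x'-x)\,h_I(x,x')f_I(x,x')\,dx'\,dx .
$$
The part with $x'<y_l$ vanishes by antisymmetry. Differentiating (3.4) at $a=0$ gives (5.2). ∎

Let $\mathcal M$ be the set of continuous distribution functions on $I$, and put $M_i(y)=\int_0^y\varphi_i^2$. Define a flow on $\mathcal M$ by
$$
S_\sigma M=\frac{e^\sigma M}{1-M+e^\sigma M}.
$$
It adds $\sigma$ to $\log(M/(1-M))$, and its velocity is $M(1-M)$. For $0\le h\in C_c^\infty(0,\infty)$, define three finite measures on $\mathcal M$:
$$
\nu=\mathbb E\sum_ih(\lambda_i)\,\delta_{M_i},\qquad\nu^-=\mathbb E\sum_ih(\lambda_i)\varphi_i(0)^2\,\delta_{M_i},\qquad\nu^+=\mathbb E\sum_ih(\lambda_i)\varphi_i(L)^2\,\delta_{M_i}.
$$

**Proposition 5.2.** *For every bounded Borel function $\Phi$ on $\mathcal M$ and every $\sigma>0$,*
$$
\kappa\big[\nu(\Phi\circ S_\sigma)-\nu(\Phi)\big]=\int_0^\sigma(\nu^--\nu^+)(\Phi\circ S_\tau)\,d\tau. \tag{5.4}
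$$

*Proof.* Both sides are finite signed measures applied to $\Phi$. It therefore suffices to treat $C^1$ functions of $(M(y_1),\dots,M(y_k))$. This class is preserved by the flow, so it is enough to prove
$$
(\nu^--\nu^+)(\Phi)=\kappa\int\sum_l\partial_l\Phi\cdot M(y_l)(1-M(y_l))\,\nu(dM). \tag{5.5}
$$

Take a smooth partition of unity $(\theta_m)$ on $\operatorname{supp}h$, subordinate to intervals of length $\varepsilon$. Choose smooth $f_m$ with values in $[0,1]$ that equal $1$ on $\operatorname{supp}\theta_m$ and are supported in intervals of length $3\varepsilon$. We may assume that these intervals have bounded overlap. Apply (5.2) to each pair $(f_m,h\theta_m)$ and sum over $m$.

Fix $\omega$. The eigenvalues are simple, so for small $\varepsilon$ each $\operatorname{supp}f_m$ contains at most one of them. The $m$th terms on both sides vanish unless $(h\theta_m)(\lambda_i)\ne0$ for some $i$. In that case $\tau_l=M_i(y_l)$, and the double integral equals $(h\theta_m)(\lambda_i)M_i(y_l)(1-M_i(y_l))$. So the two sums converge pointwise to the integrands of (5.5).

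By (5.1), the left sum is bounded by $C(K(0,0)+K(L,L))$. The right sum is bounded by
$$
C\sum_m\|(h\theta_m)(K_I)\|_{\rm HS}\,\|f_m(K_I)\|_{\rm HS}\le C\operatorname{tr}K_I.
$$
Dominated convergence proves (5.5). ∎

### 5.2. Pure point spectrum

Call a unit vector $\varphi$ *$\Lambda$-localized* if there is a center $x_0$ such that
$$
\int_{|x-x_0|>s}\varphi^2\le2e^{-s/\Lambda}\qquad\text{for all }s>0.
$$

**Lemma 5.3.** *For all $L,\Lambda,\lambda>0$,*
$$
\mathbb E\,\#\{i:\lambda_i>\lambda,\ \varphi_i\text{ is not }\Lambda\text{-localized}\}\le\frac{6L\,\mathbb E K(0,0)}{\kappa\Lambda\lambda}.
$$

*Proof.* The quantile function $y(\cdot)$ and the widths $\Delta_r$ depend only on $M$. Let $B$ be the set of $M$ such that $\Delta_r>\Lambda r$ for some $r>0$. If $M_i\notin B$, then $\varphi_i$ is $\Lambda$-localized with center $y(0)$.

The quantile function of $S_\sigma M$ is $y(\cdot-\sigma)$. Hence $S_\sigma M\in B$ only if the centered maximal function of the measure $dy$ exceeds $\Lambda/2$ at $-\sigma$. This measure has mass at most $L$. The Hardy–Littlewood inequality gives
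$$
\int_{\mathbb R}\mathbf 1_B(S_\sigma M)\,d\sigma\le 6L/\Lambda\qquad\text{for every }M\in\mathcal M .
$$
In particular, $\sigma\mapsto\nu(\mathbf 1_B\circ S_\sigma)$ is integrable, so it tends to zero along a sequence $\sigma\to\infty$. Applying (5.4) along this sequence gives
$$
\kappa\,\nu(B)\le\int_0^\infty\nu^+(\mathbf 1_B\circ S_\tau)\,d\tau\le\frac{6L}{\Lambda}\,\nu^+(\mathcal M).
$$
If $h\le\mathbf 1_{(\lambda,\infty)}$, then $\nu^+(\mathcal M)\le\mathbb EK(0,0)/\lambda$ by (5.1). Let $h$ increase to this indicator. ∎

*Proof of Theorem 2.5.*

**Step 1: self-adjointness.** The operator is symmetric and nonnegative. So it suffices to show that $v\in L^2(\mathbb R)$ and $\int K(x,y)v(y)\,dy=-v(x)$ together force $v=0$. Let $\chi(x)=(1-|x|/R)_+$. Then
$$
0\le\langle\chi v,K\chi v\rangle=-\|\chi v\|^2-\frac12\iint(\chi(x)-\chi(y))^2K(x,y)v(x)v(y)\,dx\,dy .
$$
By (3.1) and the Schur test, the last integral is $O(R^{-1})\|v\|^2$. Letting $R\to\infty$ gives $v=0$.

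We keep the name $K$ for the closure. If intervals $I_m$ exhaust $\mathbb R$, then $K_{I_m}v\to Kv$ for every compactly supported $v$. Hence $K_{I_m}\to K$ in the strong resolvent sense.

**Step 2: choice of intervals.** Fix positive rationals $R,\lambda,\Lambda$. Call an eigenfunction of $K_I$ with eigenvalue above $\lambda$ *good* if it is $\Lambda$-localized, and *bad* otherwise.

Average Lemma 5.3 over the positions of a window of length $2R$ in the middle half of $[0,L]$, and use stationarity. This gives deterministic intervals $I_m$ exhausting $\mathbb R$ for which
$$
X_m=\sum_{\varphi_i\text{ bad}}\int_{-R}^R\varphi_i^2\qquad\text{satisfies}\qquad\mathbb EX_m\le\frac{CR}{\Lambda\lambda}.
$$
By Fatou's lemma, $\liminf_mX_m$ obeys the same bound. Hence, almost surely, for all rational $R$ and $\lambda$,
$$
\inf_\Lambda\,\liminf_mX_m=0. \tag{5.6}
$$

**Step 3: passage to the limit.** Let $P$ be the projection onto the orthogonal complement of all eigenfunctions of $K$ that have positive eigenvalue and are $\Lambda$-localized for some $\Lambda$. Take $f\in C_c(\lambda,\infty)$ with $|f|\le1$, and a unit vector $v$ supported in $[-R,R]$. We claim that
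$$
\|Pf(K)v\|^2\le\liminf_mX_m. \tag{5.7}
$$
We have
$$
f(K_{I_m})v=\sum_if(\lambda_i)\langle\varphi_i,v\rangle\varphi_i\longrightarrow f(K)v .
$$
The bad terms have total squared norm at most $X_m$. Pass to a subsequence along which $X_m$ converges to its lower limit.

A good eigenfunction has half of its mass within distance $\Lambda\log4$ of its center. By (5.1) and (3.1), at most $C(1+|k|)$ good eigenfunctions are centered in $[k,k+1]$, uniformly in $m$. So the good terms centered outside $[-S,S]$ have total squared norm at most
$$
C\sum_{|k|\ge S-1}(1+|k|)\,e^{-(|k|-R-1)/\Lambda},
$$
which tends to zero as $S\to\infty$.

The number of good terms centered in $[-S,S]$ is bounded in $m$. Their eigenfunctions have uniformly small tails. They are also locally precompact, because $\varphi_i=\lambda_i^{-1}\mathbf 1_{I_m}K\varphi_i$ and $\mathbf 1_JK$ is Hilbert–Schmidt for bounded $J$.

So along a further subsequence, those with $\lambda_i\in\operatorname{supp}f$ converge in $L^2(\mathbb R)$, together with their eigenvalues and centers. Testing against compactly supported functions shows that the limits are eigenfunctions of $K$. They are $\Lambda$-localized, so $P$ annihilates them. Letting $S\to\infty$ proves (5.7).

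By (5.6), $Pf(K)v=0$ for all such $f$ and $v$. The localized eigenfunctions therefore span the orthogonal complement of the null space of $K$. The Gram–Schmidt procedure in each eigenspace gives an orthonormal basis of eigenfunctions with exponentially small $L^2$ tails. Pointwise decay follows from the eigenvalue equation and (3.1). ∎

### 5.3. The spectral measure of the half-line

The operators $A_{[0,L]}$ increase with $L$. By the monotone convergence theorem for quadratic forms [34], they converge in the strong resolvent sense to the self-adjoint operator $A_+$ with form $\int_0^\infty\langle v,\psi_y\rangle^2dy$.

Let $\mu_L$ and $\mu$ be the spectral measures of $\psi_0$ for $A_{[0,L]}$ and $A_+$. Both have mass $K(0,0)$, and $\mu_L\to\mu$ weakly. On $(0,\infty)$,
$$
\mu_L=\sum_iw_i\delta_{\lambda_i},\qquad w_i=\lambda_i\varphi_i(0)^2 .
$$

**Proposition 5.4.** *The measure $\mu$ is purely atomic. Its atoms $(\lambda,w)$ form a Poisson process on $(0,\infty)^2$ with intensity*
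$$
\frac{N(\lambda)}{\kappa\lambda}\,d\lambda\;e^{-w/\kappa\lambda}\,\frac{dw}{w}.
$$

*Proof.* Let $f,k\in C_c^\infty(0,\infty)$ with $f\ge0$, and let $\theta\ge0$. Apply (5.2) to the functions $\lambda f(\lambda)$ and $h(\lambda)=\lambda k(\lambda)$, with one point $y$ and with $\Phi(\tau)=e^{-\theta\tau/y}$ for $\tau\ge0$. Letting $y\downarrow0$ gives
$$
\mathbb E\big[e^{-\theta\mu_L(f)}\big(\mu_L(k)-h_{[0,L]}(L,L)\big)\big]=-\theta\kappa\,\mathbb E\big[e^{-\theta\mu_L(f)}\mu_L(\lambda kf)\big].
$$
As in (5.3), $h_{[0,L]}(L,L)=\partial_L\operatorname{tr}g(K_{[0,L]})$ with $g'=k$. Its average over $L\in[0,L']$ is therefore $\int kN_{L'}\,d\lambda$, which converges to $\int kN\,d\lambda$ by Theorem 2.1.

All terms are bounded in $L^2(\mathbb P)$ by (5.1), and $\mu_L(f)\to\mu(f)$ almost surely. Averaging the identity over $L$ thus yields
$$
\mathbb E\big[e^{-\theta\mu(f)}\,\mu\big(k(1+\theta\kappa\lambda f)\big)\big]=\mathbb E\big[e^{-\theta\mu(f)}\big]\int kN\,d\lambda .
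$$
Choose $k=f/(1+\theta\kappa\lambda f)$ and integrate over $\theta\in[0,1]$:
$$
\mathbb E\,e^{-\mu(f)}=\exp\Big(-\int_0^\infty\log(1+\kappa\lambda f(\lambda))\,\frac{N(\lambda)}{\kappa\lambda}\,d\lambda\Big).
$$
This is the Laplace functional of the stated random measure on $(0,\infty)$. Finally, $\mathbb E\mu((0,\infty))=\int N\,d\lambda=\mathbb EK(0,0)$ by (2.1), so $\mu$ has no mass at $0$. ∎

### 5.4. The localization length

The remaining point is that eigenfunctions with weight at the left endpoint have no mass far from it.

**Lemma 5.5.** *As $L\to\infty$, we have $\nu^\pm(\mathcal M)\to\int hN\,d\lambda/\lambda$. If $y_L\le L$ and $y_L\to\infty$, then*
$$
\int(1-M(y_L))\,\nu^-(dM)\to0 .
$$

*Proof.* We have $\nu^-(\mathcal M)=\mathbb E\mu_L(h/\lambda)$, and $\mathbb E\mu=N\,d\lambda$ by Proposition 5.4. This proves the first claim for $\nu^-$. The claim for $\nu^+$ follows by reflection.

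For the second claim, we first show that the atoms of $\mu$ do not split in finite volume. Put $k=h/\lambda^2$ and
$$
V_L=\sum_ik(\lambda_i)w_i^2,\qquad V=\sum_{\text{atoms of }\mu}k(\lambda)w^2 .
$$
Apply (5.5) with $\Phi(M)=M(y)$, divide by $y$, and let $y\downarrow0$:
$$
\mathbb E\sum_ih(\lambda_i)\varphi_i(0)^2\big(\varphi_i(0)^2-\varphi_i(L)^2\big)=\kappa\,\nu^-(\mathcal M).
$$
Hence $\liminf\mathbb EV_L\ge\kappa\int hN\,d\lambda/\lambda$. By Proposition 5.4, the right side equals $\mathbb EV$.

On the other hand, $V_L$ is the integral of the upper semicontinuous function $k(\lambda)\mathbf 1_{\lambda=\lambda'}$ against $\mu_L\otimes\mu_L$. So $\limsup V_L\le V$ almost surely. Since $V_L\le CK(0,0)^2$, it follows that $V_L\to V$ in $L^1$. It suffices to prove the lemma along subsequences on which this convergence is almost sure.

Fix such a subsequence and such an $\omega$. Let $\lambda$ be an atom of $\mu$ with weight $w$ and $h(\lambda)>0$. Let $O$ be a small open interval around $\lambda$ with $\mu(\partial O)=0$. Upper semicontinuity on the complement of $O$ gives
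$$
\liminf_L\sum_{\lambda_i\in O}k(\lambda_i)w_i^2\ge k(\lambda)w^2 .
$$
The sum is at most $\sup_Ok\cdot\mu_L(O)\cdot\max_{\lambda_i\in O}w_i$. Shrinking $O$, we find eigenvalues $\lambda^L\to\lambda$ whose weights converge to $w$.

Let $e$ be a weak limit point of the corresponding unit eigenvectors of $A_{[0,L]}$. Strong resolvent convergence gives $A_+e=\lambda e$. Moreover, $\|e\|\le1$ and $\langle e,\psi_0\rangle^2=w$. Since $w$ is the squared norm of the projection of $\psi_0$ onto the eigenspace of $\lambda$, we must have $\|e\|=1$.

By (5.1), along the subsequence defining $e$, the corresponding distribution functions satisfy
$$
M^L(y)\longrightarrow\frac1\lambda\int_0^y\langle e,\psi_x\rangle^2dx .
$$
As $y\to\infty$, the right side tends to $\lambda^{-1}\langle e,A_+e\rangle=1$. Therefore $M^L(y_L)\to1$.

Since $\mu$ is purely atomic, finitely many atoms carry all but an arbitrarily small part of $\mu(h/\lambda)$. Also, $\mu_L(h/\lambda)\to\mu(h/\lambda)$. Hence
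$$
\sum_ih(\lambda_i)\varphi_i(0)^2(1-M_i(y_L))\to0
$$
almost surely. This sum is bounded by $CK(0,0)$, so its expectation tends to zero as well. ∎

*Proof of Theorem 2.6.* By linearity we may assume $h\ge0$. Let $\Phi_y(M)$ be $\log\frac{M(y)}{1-M(y)}$ truncated to $[-r,r]$. Divide (5.4) by $\sigma$ and let $\sigma\downarrow0$:
$$
\kappa\,\nu\Big(-r\le\log\tfrac{M(y)}{1-M(y)}<r\Big)=\nu^-(\Phi_y)-\nu^+(\Phi_y).
$$
The integral of the left side over $y\in[0,L]$ is $\kappa\,\mathbb E\sum_ih(\lambda_i)\Delta_r(\varphi_i)$.

Take $y=sL$ with $s\in(0,1)$. By Lemma 5.5 and its mirror image,
$$
\nu^-(\Phi_y)\to r\int hN\,\frac{d\lambda}\lambda,\qquad\nu^+(\Phi_y)\to-r\int hN\,\frac{d\lambda}\lambda .
$$
Both quantities are bounded uniformly in $s$ and $L$. Integrating over $s$ and using $\kappa=2\beta^2$ completes the proof. ∎

## Appendix A. The semi-discrete approximation

*Proof of Lemma 3.3.* For $l\ge0$, let $\gamma_l$ be the density of a sum of $l+1$ independent exponential variables of mean $\eta$. Put $\gamma_l=0$ for $l<0$. Expanding the Wick exponentials in $U$ gives
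$$
Z^{(n)}(x,y)=\sum_{k\ge0}\beta^k\int f_{n,k}\,W(ds_1dv_1)\cdots W(ds_kdv_k),\qquad f_{n,k}=\prod_{i=0}^k\gamma_{j_{i+1}-j_i}(z_{i+1}-z_i).
$$
Here $(j_i,z_i)=(\lceil s_i/\delta\rceil,\,v_i+j_i\eta)$ for $1\le i\le k$, while $(j_0,z_0)=(1,y)$ and $(j_{k+1},z_{k+1})=(n,x+n\eta)$.

The kernel $f_{n,k}$ is supported on ordered tuples, so the $k$th term has second moment $\beta^{2k}\|f_{n,k}\|^2$. The chaos expansion of $Z(x,y)$ has the same form, with kernels $f_k=\prod_i\rho_{s_{i+1}-s_i}(v_{i+1}-v_i)$.

By Stirling's formula, $\|\gamma_l\|_\infty\le((l+1)\delta)^{-1/2}$. Bound one copy of each factor of $f_{n,k}^2$ in this way, and convolve the remaining copies. The convolution is $\gamma_{n-1+k}\le t^{-1/2}$. Therefore
$$
\|f_{n,k}\|^2\le t^{-1/2}\,\delta^k\sum_{l_0+\dots+l_k=n-1}\ \prod_{i=0}^k\big((l_i+1)\delta\big)^{-1/2}. \tag{A.1}
$$
The largest $l_i$ satisfies $(l_i+1)\delta\ge t/(k+1)$. Insert the factor $e^{\theta t}\prod e^{-\theta l_i\delta}\ge1$, with the product taken over the other indices, and sum over those indices freely. This gives, for every $\theta>0$,
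$$
\|f_{n,k}\|^2\le t^{-1}e^{\theta t}(k+1)^{3/2}\big(\sqrt\delta+\sqrt{\pi/\theta}\big)^k .
$$
For $\theta$ and $n$ large, the series $\sum_k\beta^{2k}\|f_{n,k}\|^2$ is thus dominated by a convergent series that does not depend on $n,x,y$.

It remains to show that $f_{n,k}\to f_k$ in $L^2$ for each fixed $k$. Fix a small $\varepsilon>0$. By the same estimate, the region where some $s_{i+1}-s_i$ is less than $\varepsilon$ contributes at most $C_k\sqrt{\varepsilon+\delta}$ to (A.1). Its contribution to $\|f_k\|^2$ also vanishes as $\varepsilon\to0$.

Outside this region the kernels are uniformly bounded, and $f_{n,k}\to f_k$ pointwise by the local central limit theorem. For fixed times,
$$
\int f_{n,k}\,dv=\gamma_{n-1+k}(x-y+n\eta)\longrightarrow\rho_t(x-y)=\int f_k\,dv.
$$
Scheffé's lemma and bounded convergence give convergence in $L^1$ outside the region, and hence in $L^2$. Letting $\varepsilon\to0$ finishes the proof. ∎

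## References

[1] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

[2] T. Alberts, K. Khanin, J. Quastel. The continuum directed random polymer. *J. Stat. Phys.* 154 (2014).

[3] G. Amir, I. Corwin, J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Comm. Pure Appl. Math.* 64 (2011).

[4] G. Barraquand, P. Le Doussal. A stationary model of non-intersecting directed polymers. *J. Phys. A* 56 (2023).

[5] A. Borodin, V. Gorin. Moments match between the KPZ equation and the Airy point process. *SIGMA* 12 (2016), 102.

[6] P. Calabrese, P. Le Doussal, A. Rosso. Free-energy distribution of the directed polymer at high temperature. *EPL* 90 (2010).

[7] I. Corwin, P. Ghosal, A. Hammond. KPZ equation correlations in time. *Ann. Probab.* 49 (2021).

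[8] A. De Luca, P. Le Doussal. Free energy distribution for two non-crossing directed polymers on the cylinder. arXiv:2611.23981.

[9] V. Dotsenko. Bethe ansatz derivation of the Tracy–Widom distribution for one-dimensional directed polymers. *EPL* 90 (2010).

[10] F. J. Dyson. The dynamics of a disordered linear chain. *Phys. Rev.* 92 (1953).

[11] T. Emig, M. Kardar. Probability distributions of line lattices in random media from the 1D Bose gas. *Nucl. Phys. B* 604 (2001).

[12] H. L. Frisch, S. P. Lloyd. Electron levels in a one-dimensional random lattice. *Phys. Rev.* 120 (1960).

[13] Y. V. Fyodorov, P. Le Doussal. Exact spectral integrability of a finite-channel random Schrödinger operator: from fermionization of the Dyson–Riccati gas to Kontsevich integral. arXiv:2610.27154.

[14] G. Gallavotti, E. Verboven. On the classical KMS boundary condition. *Nuovo Cimento B* 28 (1975).

[15] M. Gekhtman, M. Shapiro, A. Vainshtein. Poisson geometry of directed networks in a disk. *Selecta Math.* 15 (2009).

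[16] I. Goldsheid, S. Molchanov, L. Pastur. A pure point spectrum of the stochastic one-dimensional Schrödinger operator. *Funct. Anal. Appl.* 11 (1977).

[17] Y. Gu, J. Quastel. Integration by parts and invariant measure for KPZ. Preprint, 2024.

[18] Y. Gu, J. Quastel, T. Xian. Height function covariance and point-to-line coalescence in the directed landscape. arXiv:2611.33444.

[19] B. I. Halperin. Green's functions for a particle in a one-dimensional random potential. *Phys. Rev.* 139 (1965).

[20] K. Johansson. Discrete polynuclear growth and determinantal processes. *Comm. Math. Phys.* 242 (2003).

[21] M. Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. *Nucl. Phys. B* 290 (1987).

[22] A. Klein, J. Lacroix, A. Speis. Localization for the Anderson model on a strip with singular potentials. *J. Funct. Anal.* 94 (1990).

[23] P. Le Doussal, S. N. Majumdar, A. Rosso, G. Schehr. Exact short-time height distribution in the one-dimensional Kardar–Parisi–Zhang equation and edge fermions at high temperature. *Phys. Rev. Lett.* 117 (2016).

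[24] C. H. Lun, J. Warren. Continuity and strict positivity of the multi-layer extension of the stochastic heat equation. *Electron. J. Probab.* 25 (2020).

[25] J. Moser. Finitely many mass points on the line under the influence of an exponential potential: an integrable system. *Lecture Notes in Physics* 38, Springer, 1975.

[26] S. Mu, A. A. Saberi, M. Kardar. A spectral route to directed-polymer glasses. arXiv:2608.03730.

[27] F. Nakano, H. D. Trinh, K. D. Trinh. The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes. arXiv:2601.13674.

[28] M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. *Electron. J. Probab.* 26 (2021).

[29] N. O'Connell, M. Yor. Brownian analogues of Burke's theorem. *Stochastic Process. Appl.* 96 (2001).

[30] A. Pinkus. Spectral properties of totally positive kernels and matrices. In *Total Positivity and Its Applications*, Kluwer, 1996.

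[31] A. Pinkus. *Totally Positive Matrices.* Cambridge University Press, 2010.

[32] F. Rassoul-Agha, X. Shen, R. Zhang, G. Zheng. Coalescence and fluctuations of O'Connell–Yor polymers via the free-energy correlation profile. arXiv:2609.02064.

[33] T. Sasamoto, H. Spohn. One-dimensional Kardar–Parisi–Zhang equation: an exact solution and its universality. *Phys. Rev. Lett.* 104 (2010).

[34] B. Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. *J. Funct. Anal.* 28 (1978).

[35] C. A. Tracy, H. Widom. Level-spacing distributions and the Airy kernel. *Comm. Math. Phys.* 159 (1994); On orthogonal and symplectic matrix ensembles. *Comm. Math. Phys.* 177 (1996).

[36] B. Virág. The heat and the landscape I. arXiv:2008.07241.

[37] X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
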